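\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Square summability and the equivalence of Riesz products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two Riesz products on the circle with the same frequencies,
$\lambda_{n+1}\ge 3\lambda_n$, and arbitrary coefficients. Adapting a
martingale argument of Johansson and \"Oberg, we prove that they are
equivalent on the set where the relative differences of their factors are
{\em square summable}, and mutually singular off this set. We deduce that the
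Kakutani dichotomy fails for Riesz products: two of them can be equivalent on
one half of the circle and singular on the other. We also obtain sharp
criteria for equivalence in terms of the coefficients.
\end{abstract}
\maketitle

\section{Introduction}\noindent
Let $\TT=\mathbb R/2\pi\mathbb Z$, with normalized Lebesgue measure $dt$. Fix
positive integers $\lambda_n$, $n\ge1$, with $\lambda_{n+1}\ge3\lambda_n$.
Given complex numbers with $|a_n|\le1$ and $|b_n|\le1$, put
$$
p_n(t)=1+\re\big(a_ne^{i\lambda_nt}\big),\qquad
q_n(t)=1+\re\big(b_ne^{i\lambda_nt}\big),
$$
and let $P_N=p_1\cdots p_N$ and $Q_N=q_1\cdots q_N$. The measures $P_N\,dt$
and $Q_N\,dt$ converge weakly to probability measures $\mu$ and $\nu$, called
{\em Riesz products} after the example $\prod(1+\cos4^nt)$ of F.~Riesz
\cite{riesz}.

A classical problem is to decide when $\mu$ and $\nu$ are equivalent
($\mu\sim\nu$) and when they are mutually singular ($\mu\perp\nu$). In
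particular, one asks whether one of the two always holds, as in Kakutani's
theorem on product measures \cite{kakutani}.

Zygmund \cite{zygmund} proved this dichotomy when $\nu$ is Lebesgue measure.
Brown and Moran \cite{bm} and Peyri\`ere \cite{pey} showed that
$\sum|a_n-b_n|^2=\infty$ implies $\mu\perp\nu$, and that convergence of the
series implies $\mu\sim\nu$ if the coefficients stay away from the unit
circle. The difficulty therefore lies with factors that vanish, or nearly
vanish. For these, equivalence is known under the Brown--Moran--Ritter
condition (see \cite{ritter,ks})
\begin{equation}\label{bmr}
\sum_n\frac{|a_n-b_n|^2}{2-|a_n+b_n|}<\infty,
\end{equation}
and, by Parreau \cite{parreau}, when $|a_n|=|b_n|$ and
$\sum|a_n-b_n|^2<\infty$. Here and below $0/0=0$.

Kilmer and Saeki \cite{ks} gave further sufficient conditions. They and Fan
\cite{fan1} also studied products whose factors are given independent random
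phases. There the answer is governed by Kakutani's series
\begin{equation}\label{kak}
\sum_n\kappa_n,\qquad \kappa_n=\int\big(\sqrt{p_n}-\sqrt{q_n}\big)^2dt,
\end{equation}
whose terms are comparable to
$|a_n-b_n|^2+(|a_n|-|b_n|)^2(2-|a_n+b_n|)^{-1/2}$. If each $\lambda_n$ divides
$\lambda_{n+1}$, Riesz products are $G$-measures and the dichotomy can be
obtained from ergodicity; see Brown \cite{brown} and Brown and Dooley
\cite{bd}. Ergodicity without divisibility is studied in \cite{parreau}. As
far as we know, both the general criterion and the general dichotomy have
remained open.

We settle both questions. We show that $\mu$ and $\nu$ are equivalent on the
set where
\begin{equation}\label{D}
D(t)=\sum_{n=1}^\infty\left(\frac{q_n(t)-p_n(t)}{q_n(t)+p_n(t)}\right)^2
\end{equation}
is finite, and singular on the set where it is infinite. Both sets can have
positive measure, so the dichotomy is false. Moreover, convergence of
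\eqref{kak} is neither necessary nor sufficient for equivalence, even for the
most familiar products. For $0\le\epsilon_n\le 1$, the products
$\prod(1+\cos\ell^nt)$ and $\prod(1+(1-\epsilon_n)\cos\ell^nt)$ are equivalent
precisely when $\sum\epsilon_n^{2}<\infty$ if $\ell=3$, and precisely when
$\sum\epsilon_n^{5/4}<\infty$ if $\ell=4$. Kakutani's series would give the
exponent $3/2$ in both cases.

The method comes from the work of Johansson and \"Oberg \cite{jo1,jo2} on
$g$-measures and $G$-measures. In \cite{jo2} they introduce an auxiliary chain
in order to have a forward filtration. Along it, they split the logarithm of a
likelihood ratio into a previsible part and a martingale, and bound both by a
sum of squares, uniformly over all chains. The general theory of such
previsible criteria is due to Kabanov, Liptser and Shiryaev \cite{kls}.

Two things used in \cite{jo2} are missing here: there is no shift, and the
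factors are not bounded away from zero. We replace the shift by a chain of
noisy observations of $t$, for which every conditional law is $\nu$ times a
nonnegative trigonometric polynomial. We replace positivity by an inequality
showing that no such law can concentrate near the zeros of the factors. That
inequality uses the Fej\'er--Riesz factorization in the way familiar from
proofs of Bernstein-type inequalities.

Two questions that we leave open are stated in the last section.

\section{Results and proofs}\noindent

\begin{thm}\label{main}
Let $A=\{t:D(t)<\infty\}$. The restrictions of $\mu$ and $\nu$ to $A$ are
equivalent, and $P_N/Q_N$ converges to $d\mu/d\nu$ in $\nu$-measure on $A$.
The restrictions to $\TT\setminus A$ are mutually singular. In particular,
$\nu\ll\mu$ if and only if $D<\infty$ $\nu$-a.e., and $\nu\perp\mu$ if and
only if $D=\infty$ $\nu$-a.e.
\end{thm}

The next theorem shows that the set $A$ obeys no zero--one law.

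\begin{thm}\label{counter}
{\rm(i)} There are Riesz products $\mu,\nu$ with real coefficients and common
frequencies $\lambda_n\in\{4^n,4^n+1\}$ that are equivalent on $\{\cos t<0\}$
and singular on $\{\cos t>0\}$. Both measures charge both half circles.

{\rm(ii)} For every $G_\delta$ set $S\subset\TT$ there are two Riesz products
with common frequencies that are singular on $S$ and equivalent off $S$.

{\rm(iii)} There are Riesz products with common frequencies such that
$\nu\ll\mu$ but $\mu\not\ll\nu$.
\end{thm}

In many cases the criterion reduces to a numerical series. Write
$\tau_n=\prod_{k>n}q_k$ for the Riesz product formed by the tail of $\nu$, and
put
$$
\gamma(\ell)=\frac12\Big(1+\frac{\log2}{\log\ell}\Big),\qquad \ell\ge3.
$$

\begin{thm}\label{crit}
{\rm(i)} Suppose that $\lambda_n$ divides $\lambda_{n+1}$ for all $n$. Then
$\mu\sim\nu$ if
\begin{equation}\label{tail}
\sum_n\int\big(\sqrt{p_n}-\sqrt{q_n}\big)^2d\tau_n
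\end{equation}
converges, and $\mu\perp\nu$ if it diverges.

{\rm(ii)} Suppose that $\lambda_{n+1}\ge\ell\lambda_n$ for all $n$, where
$\ell\ge3$. Then $\mu\sim\nu$ whenever
\begin{equation}\label{suff}
\sum_n\left(|a_n-b_n|^2+
\frac{(|a_n|-|b_n|)^2}{(2-|a_n+b_n|)^{\gamma(\ell)}}\right)<\infty .
\end{equation}

{\rm(iii)} Suppose that $\sum(\lambda_n/\lambda_{n+1})^3<\infty$. Then
$\mu\sim\nu$ if \eqref{kak} converges, and $\mu\perp\nu$ if it diverges. On
the other hand, for any frequencies as in {\rm(i)} with
$\sum(\lambda_n/\lambda_{n+1})^3=\infty$, there are coefficients for which
\eqref{kak} diverges and $\mu\sim\nu$.
\end{thm}

Since $\gamma(3)=0.815\ldots<1$, part (ii) improves on \eqref{bmr} for all
frequencies, and it contains the case $|a_n|=|b_n|$. Our last theorem is a
consequence of Theorem~\ref{crit}, so we prove it first.

\begin{thm}\label{classical}
Let $\lambda_n=\ell^n$ for an integer $\ell\ge3$, and let
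$\gamma=\gamma(\ell)$. Take $b_n=1$ and $a_n=1-\epsilon_n$ with
$0\le\epsilon_n\le1$. For odd $\ell$, we have $\mu\sim\nu$ if and only if
$\sum\epsilon_n^2<\infty$. For even $\ell$, we have $\mu\sim\nu$ if and only
if $\sum\epsilon_n^{2-\gamma}<\infty$. Moreover, for no integer $\ell\ge3$ can
the exponent $\gamma(\ell)$ in \eqref{suff} be lowered.
\end{thm}

We write $x\lesssim y$ if $x\le Cy$, and $x\asymp y$ if
$x\lesssim y\lesssim x$. In the next proof $C$ may depend on $\ell$.
Everywhere else it is an absolute constant.

\begin{proof}
Put $\theta=\ell^nt$ and $\epsilon=\epsilon_n$; we may assume $\epsilon>0$.
The image of $\tau_n$ in the variable $\theta$ is
$\tau=\prod_{k\ge1}(1+\cos\ell^k\theta)$. Let $I_n$ be the $n$th term of
\eqref{tail}. Then
$I_n\ge\frac18\epsilon^2\int\cos^2\theta\,d\tau=\epsilon^2/16$. If $\ell$ is
odd, then $1+\cos\ell\theta\le\ell^2(1+\cos\theta)$, so
$I_n\le\epsilon^2\int(1+\cos\theta)^{-1}d\tau\le\ell^2\epsilon^2$. This
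settles the odd case.

Let $\ell$ be even. Sufficiency is Theorem~\ref{crit}(ii). For
$|\theta-\pi|\le\sqrt\epsilon$ we have $p_n+q_n\le2\epsilon$ and
$|p_n-q_n|\ge\epsilon\cos1$. As $\tau$ has period $\pi$, this gives
$I_n\gtrsim\epsilon\,\tau([-\sqrt\epsilon,\sqrt\epsilon])$. Let $J\ge0$ be
minimal with $\pi\ell^{-J-1}\le\sqrt\epsilon$. On the interval
$|\theta|\le\pi\ell^{-J-1}$, the first $J$ factors of $\tau$ have product
$\gtrsim2^J$. The product of the other factors gives this interval mass
$\ell^{-J-1}$, by periodicity. Hence
$I_n\gtrsim\epsilon(2/\ell)^J\gtrsim\epsilon^{2-\gamma}$, which proves
necessity.

For the last assertion, take $b_n=-1$ and $a_n=-1+j^{-1/(2-\gamma)}$ if
$n=j^2$, and $a_n=b_n=1$ if $n$ is not a square. The same estimate, now made
at $\theta=0$, gives $I_{j^2}\gtrsim1/j$ for large $j$, since $J=O(\log j)$.
Thus $\mu\perp\nu$, although \eqref{suff} holds with any exponent smaller than
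$\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We start with some standard facts. The word polynomial will mean trigonometric
polynomial. We have $\lambda_1+\dots+\lambda_N<\lambda_{N+1}/2$, and the
nonzero frequencies of $\tau_N$ have modulus at least $\lambda_{N+1}$.
Therefore, for $N\ge0$,
\begin{equation}\label{cut}
\int gf_1\cdots f_N\,d\tau_N=\int gf_1\cdots f_N\,dt
\end{equation}
whenever $\deg g\le\lambda_{N+1}/2$ and $\deg f_n\le\lambda_n$. Next, if a
finite measure $\omega$ is invariant under rotation by $2\pi/\lambda$, then
\begin{equation}\label{per}
\int g\,d\omega=\omega(\TT)\int g\,dt\qquad\text{whenever }\deg g<\lambda .
\end{equation}
Taking a Fej\'er kernel for $g$ in \eqref{cut}, we get
$\nu(\{t\})\le2^{N+1}/\lambda_{N+1}$. So Riesz products have no atoms, and we
may ignore the zeros of the factors when dividing by them.

Put $u_n=(q_n-p_n)/(q_n+p_n)$, so that $|u_n|\le1$ and $D=\sum u_n^2$. The
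singular half of the theorem is a Hellinger-type computation in the spirit of
\cite{kakutani,bm}.

\begin{lem}\label{sing}
The restrictions of $\mu$ and $\nu$ to $\TT\setminus A$ are singular.
\end{lem}
\begin{proof}
We have $(1-u_n^2)^{-1}=(p_n+q_n)^2/(4p_nq_n)$. By the Cauchy--Schwarz
inequality,
$$
\Big(\int\prod_{n\le N}(1-u_n^2)^{-1/2}\,d(\mu\wedge\nu)\Big)^2\le
\int\prod_{n\le N}\frac{p_n+q_n}{2p_n}\,d\mu
\int\prod_{n\le N}\frac{p_n+q_n}{2q_n}\,d\nu .
$$
Each integral on the right is the total mass of a Riesz product, and so equals
$1$. By monotone convergence, $D<\infty$ almost everywhere for
$\mu\wedge\nu$.
\end{proof}

For the other half we need a filtration. For $k\ge0$ let $K_k$ be the Jackson
kernel proportional to $(\sin(Mt/2)/\sin(t/2))^8$, where
$M=1+\lfloor2^{k-2}\rfloor$, normalized to have integral $1$. It is a
polynomial of degree at most $2^k$, and $K_k(t)\lesssim M(1+M|t|)^{-8}$ for
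$|t|\le\pi$.

\begin{defn}
Let $t$ have law $\nu$, let $\xi_k\in[-\pi,\pi]$ have density $K_k$, and let
$t,\xi_0,\xi_1,\dots$ be independent. The {\em observation chain} of $\nu$ is
the sequence $Y_k=t+\xi_k$. We put $\CF_k=\sigma(Y_0,\dots,Y_{k-1})$, with
$\CF_0$ trivial.
\end{defn}

We write $\EE$ for expectation in this probability space. Note that
\begin{equation}\label{mom}
\EE(1+2^k|\xi_k|)^6\lesssim1 .
\end{equation}
In particular $Y_k\to t$ almost surely, so the chain determines $t$. By Bayes'
formula, the law of $t$ given $\CF_k$ is proportional to $\Pi_k\nu$, where
$$
\Pi_k(t)=\prod_{j<k}K_j(Y_j-t)
$$
is a nonnegative polynomial of degree at most $2^k-1$. The next two lemmas
give estimates that are uniform over all such conditional laws.

\begin{lem}\label{outer}
Let $g\ge0$ be a polynomial, and let $f_j=1+\re(c_je^{il_jt})$ be finitely
many factors, with $|c_j|\le1$ and integers $l_j\ge1$. If
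$\deg g+\sum l_j\le d$, then for all $y>0$,
$$
\int g\prod_j\big(f_j+\tfrac12l_j^2y^2\big)\,dt\le e^{dy}\int g\prod_jf_j\,dt .
$$
\end{lem}
\begin{proof}
By the Fej\'er--Riesz theorem, $g$ is a nonnegative constant times a product
of at most $\deg g$ factors $|1-\beta e^{it}|^2$ with $|\beta|\le1$. Likewise
$f_j=|1-\beta_je^{il_jt}|^2/(1+|\beta_j|^2)$ with $|\beta_j|\le1$. Thus
$g\prod f_j=|F(e^{it})|^2$, where $F(z)$ is a constant times the product of
all the $1-\beta z$ and $1-\beta_jz^{l_j}$.

For $|w|\le1$ and $r=e^{-x}<1$ we have
$$
|1-rw|^2=r|1-w|^2+(1-r)(1-r|w|^2)\ge e^{-x}\big(|1-w|^2+x^2\big),
$$
because $(1-r)^2/r=4\sinh^2(x/2)\ge x^2$. Applying this to each factor gives
$$
|F(e^{-y}e^{it})|^2\ge e^{-dy}g\prod_j\big(f_j+\tfrac12l_j^2y^2\big).
$$
By Parseval's formula, the integral of the left side is at most
$\int|F(e^{it})|^2dt$.
\end{proof}

\begin{lem}\label{hardy}
Let $d\ge1$, let $g\ge0$ be a nonzero polynomial of degree at most $d$, and
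let $\nu_g$ be the probability measure proportional to $g\nu$. Put
$x_n=\lambda_n/(d\sqrt{q_n})$. Then
$$
\int\sum_{\lambda_n\le2d}x_n^2\,d\nu_g\lesssim1
\qquad\text{and}\qquad
\int\sum_{\lambda_n\le2d}x_n^{3/2}\,d\nu_g\lesssim1 .
$$
\end{lem}
\begin{proof}
Let $N$ be the number of $n$ with $\lambda_n\le2d$. Then $d\le\lambda_{N+1}/2$
and $d+\lambda_1+\dots+\lambda_N\le4d$. By \eqref{cut} and Lemma~\ref{outer}
with $y=2^j/d$,
$$
\int\prod_{n\le N}\big(1+\tfrac124^jx_n^2\big)\,d\nu_g\le\exp(2^{j+2}),
\qquad j\ge0 .
$$
The case $j=0$ gives the first bound. Let $N_j(t)$ be the number of $n\le N$
with $x_n\ge2^{-j}$. The product above is at least $(3/2)^{N_j}$, so Jensen's
inequality gives $\int N_j\,d\nu_g\lesssim2^j$. The second bound now follows
from
$$
\sum_{n\le N}x_n^{3/2}\le\sum_{n\le N}x_n^2+\sum_{j\ge1}2^{-3(j-1)/2}N_j .
\qedhere
$$
\end{proof}

We now examine a single pair of factors. Indices with $a_n=b_n$ contribute
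nothing to the sums below and are left out of them. For the other indices put
\begin{gather*}
c_n=a_n-b_n,\qquad s_n=\frac{p_n+q_n}2,\qquad
\sigma_n=\min s_n=1-\frac{|a_n+b_n|}2,\\
\chi_n=\frac{(p_n-q_n)^2}{p_n+q_n},\qquad
\alpha_n=\Big(u_n^2+\frac{|c_n|^2}{s_n}\Big)^{1/2},\qquad
\rho_n=\frac{\lambda_n}{\sqrt{s_n}} .
\end{gather*}
The parallelogram law gives $|c_n|^2\le8\sigma_n$, so $\sigma_n>0$. Also
$\chi_n=2s_nu_n^2\asymp(\sqrt{p_n}-\sqrt{q_n})^2$. One may think of $\alpha_n$
and $\rho_n$ as the local amplitude and the local frequency of $u_n$.

\begin{lem}\label{one}
With the index $n$ suppressed, the following hold.
\begin{enumerate}
\item[(a)] $s\le2q+10\sigma$ and $\chi\lesssim|c|^2+(|a|-|b|)^2/s$.
\item[(b)] There is a polynomial $T\asymp1/s$ with period $2\pi/\lambda$ such
that $\deg T\le\lambda/\sqrt\sigma$ and $\int T\,dt\le2/\sqrt\sigma$.
\item[(c)] The function $1/\rho$ is $1$-Lipschitz. For $\phi=u$ and for
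$\phi=u^2$ we have $|\phi|\le\alpha$ and $|\phi'|\lesssim\alpha\rho$.
\item[(d)] $\alpha(t')\lesssim\alpha(t)\,(1+\rho(t')|t-t'|)^2$ for all $t,t'$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $s(t_0)=\sigma$ and $\theta=\lambda(t-t_0)$. Then
$s=\sigma+(1-\sigma)(1-\cos\theta)\ge|e^{i\theta}-1|^2/4$. Hence
$$
|p-q|\le\delta+2|c|\sqrt s,\qquad\text{where }\delta=|p(t_0)-q(t_0)|\le2\sigma .
$$
It follows that $s\le q+\sigma+|c|\sqrt s\le q+5\sigma+s/2$, which is the
first claim. If $\sigma\le1/2$, then
$\delta=\big||a|^2-|b|^2\big|/|a+b|\le2\big||a|-|b|\big|$, which gives the
second. If $\sigma>1/2$, then $\chi\le|c|^2$.

(b) Write $s=|1-\beta z|^2/(1+|\beta|^2)$ with $z=e^{i\lambda t}$ and
$|\beta|\le1$. Then $|\beta|\le1-\sqrt\sigma$. For
$L=\lceil\sigma^{-1/2}\rceil$ we have $|\beta|^L\le1/e$, so we may take
$T=\big|\sum_{j=0}^{L-1}(\beta z)^j\big|^2$.

(c) We have $(s')^2\le\lambda^2(1-(s-1)^2)\le2\lambda^2s$. This gives the
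Lipschitz bound, and also
$|u'|\le|c|\lambda/(2s)+|us'|/s\le2\alpha\rho$. For $u^2$, use $|u|\le1$.

(d) By (c), the ratio $r=\sqrt{s(t)/s(t')}$ is at most $1+\rho(t')|t-t'|$. Now
$|c|/\sqrt{s(t')}\le r\alpha(t)$, and
$$
|u(t')|\le\frac{|q(t)-p(t)|+|c|\lambda|t-t'|}{2s(t')}
\le r^2\alpha(t)+r\alpha(t)\rho(t')|t-t'| .\qedhere
$$
\end{proof}

Let $k(n)$ be the largest $k\ge0$ with $2^k-1\le\lambda_n/4$, so that
$\lambda_n/8<2^{k(n)}\le2\lambda_n$. Put $\CG_n=\CF_{k(n)}$. When $n$ is fixed
we write $\Pi=\Pi_{k(n)}$. Then
$$
\deg\Pi\le\lambda_n/4,\qquad \deg(\Pi Q_{n-1})<3\lambda_n/4,
$$
and $\int\Pi\,d\nu=\int\Pi Q_{n-1}\,dt$ by \eqref{cut}. The previsible part of
our decomposition is built from
\begin{equation}\label{h}
h_n=\EE\Big[\frac{\chi_n}{q_n}\Bigm|\CG_n\Big]
=\frac{\int\Pi Q_{n-1}\chi_n\,d\tau_n}{\int\Pi Q_{n-1}\,dt}.
\end{equation}

\begin{lem}\label{previsible}
We have $\EE[u_n\mid\CG_n]=h_n/2$ and
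$$
|c_n|^2\lesssim\EE[u_n^2\mid\CG_n]\asymp\EE[\alpha_n^2\mid\CG_n]\asymp h_n .
$$
\end{lem}
\begin{proof}
By \eqref{cut} and \eqref{per},
$$
\EE[1/q_n\mid\CG_n]=1,\qquad \EE[(q_n-p_n)/q_n\mid\CG_n]=0 .
$$
Since $2u_n=(q_n-p_n)/q_n+\chi_n/q_n$, the first assertion follows.

Next, $u_n^2\ge|c_n|^2f/32$, where $f=1+\cos(2\lambda_nt+2\arg c_n)$. Let $N$
be the largest index with $\lambda_N\le5\lambda_n$. We use \eqref{cut}, and
then Lemma~\ref{outer} with $g=\Pi Q_N$, the single factor $f$,
$d=10\lambda_n$ and $y=1/\lambda_n$. This gives
$$
\int\Pi f\,d\nu=\int\Pi Q_Nf\,dt\ge2e^{-10}\int\Pi Q_N\,dt
=2e^{-10}\int\Pi\,d\nu .
$$
Thus $|c_n|^2\lesssim\EE[u_n^2\mid\CG_n]$. As $1/s_n\le2/q_n$, we obtain
$$
\EE[u_n^2\mid\CG_n]\le\EE[\alpha_n^2\mid\CG_n]
\le\EE[u_n^2\mid\CG_n]+2|c_n|^2\lesssim\EE[u_n^2\mid\CG_n].
$$

It remains to compare these with $h_n$. By Lemma~\ref{one}(a),
$$
u_n^2\le\chi_n/q_n\le4u_n^2+20\sigma_n\alpha_n^2/q_n .
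$$
By Lemma~\ref{one}(b), the function $\Pi\alpha_n^2$ is comparable to the
polynomial
$$
g=\Pi\cdot\big(\tfrac14(p_n-q_n)^2+|c_n|^2s_n\big)\,T_n^2,
$$
whose degree is at most $d=5\lambda_n/\sqrt{\sigma_n}$. The $n$th term in the
first bound of Lemma~\ref{hardy} gives
$\sigma_n\int(g/q_n)\,d\nu\lesssim\int g\,d\nu$. Hence
$h_n\lesssim\EE[\alpha_n^2\mid\CG_n]$.
\end{proof}

The variables $u_n-h_n/2$ are not martingale differences, because $u_n$ may
oscillate on scales far below $1/\lambda_{n+1}$. The following lemma shows
that they obey the same $L_2$ bound. Convergence theorems for lacunary
trigonometric series with respect to Riesz products were proved by Peyri\`ere
\cite{pey2} and Fan \cite{fan2}. What we need in addition is uniformity as
$\sigma_n\to0$.

\begin{lem}\label{bessel}
Let $\phi_n=u_n$ for all $n$, or $\phi_n=u_n^2$ for all $n$. Let $w_n$ be
bounded and $\CG_n$-measurable, and zero for all but finitely many $n$. Then
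$$
\EE\Big(\sum_nw_n\big(\phi_n-\EE[\phi_n\mid\CG_n]\big)\Big)^2
\lesssim\sum_n\EE[w_n^2h_n].
$$
\end{lem}
\begin{proof}
For $k\ge k(n)$ we define an $\CF_k$-measurable approximation $B_{n,k}$ of
$\phi_n(t)$. If $k=k(n)$, put $B_{n,k}=0$ and $Z_{n,k}=1$. If $k>k(n)$, put
$$
B_{n,k}=\phi_n(Y_{k-1})\,\mathbf 1\{\rho_n(Y_{k-1})\le2^k\},\qquad
Z_{n,k}=1+2^k|\xi_{k-1}| .
$$
In both cases $Z_{n,k}$ is independent of the pair $(t,w_n)$. With
$x_{n,k}=2^{-k}\rho_n(t)$, we claim that
\begin{equation}\label{approx}
|\phi_n(t)-B_{n,k}|\lesssim\alpha_n(t)\min(1,x_{n,k})\,Z_{n,k}^3 .
\end{equation}

If $k=k(n)$, then $x_{n,k}\gtrsim1$ and the claim is clear. Let $k>k(n)$, and
write $x=x_{n,k}$ and $Z=Z_{n,k}$. Suppose first that $xZ\le1/2$. Since
$1/\rho_n$ is $1$-Lipschitz, we have $\rho_n\le2\rho_n(t)\le2^k$ on the arc
from $t$ to $Y_{k-1}$. By Lemma~\ref{one}(c) and (d), the left side of
\eqref{approx} is then
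$\lesssim\alpha_n(t)\rho_n(t)|\xi_{k-1}|\le\alpha_n(t)xZ$. If instead
$xZ>1/2$, then $\min(1,x)Z\ge1/2$, while
$|\phi_n(t)|+|B_{n,k}|\lesssim\alpha_n(t)Z^2$ by Lemma~\ref{one}(d). This
proves \eqref{approx}.

Let $V_k=\sum_{n:\,k(n)\le k}w_n(\phi_n-B_{n,k})$. Since the chain determines
$t$, we have the orthogonal expansion
$$
\sum_nw_n\big(\phi_n-\EE[\phi_n\mid\CG_n]\big)
=\sum_{k\ge0}\big(\EE[V_k\mid\CF_{k+1}]-\EE[V_k\mid\CF_k]\big).
$$
It is therefore enough to bound
$\sum_k\EE\big(\EE[V_k\mid\CF_{k+1}]^2\big)$.

Write $\min(1,x)^2=x^{3/2}\psi(x)$, where $\psi(x)=\min(x^{1/2},x^{-3/2})$. By
\eqref{approx} and the Cauchy--Schwarz inequality,
$$
\EE[V_k\mid\CF_{k+1}]^2\lesssim
\EE\Big[\sum_nx_{n,k}^{3/2}\Bigm|\CF_{k+1}\Big]\,
\EE\Big[\sum_nw_n^2\alpha_n^2\psi(x_{n,k})Z_{n,k}^6\Bigm|\CF_{k+1}\Big],
$$
where the sums run over $n$ with $k(n)\le k$. These $n$ satisfy
$\lambda_n<2^{k+3}$, and $s_n\ge q_n/2$. So the first factor is $\lesssim1$,
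by Lemma~\ref{hardy} with $g=\Pi_{k+1}$ and $d=2^{k+2}$.

Now take expectations, and remove $Z_{n,k}^6$ by independence and
\eqref{mom}. Since $\sum_k\psi(2^{-k}\rho)\lesssim1$ uniformly in $\rho>0$,
summation over $k$ gives the bound $\sum_n\EE[w_n^2\alpha_n^2]$. By
Lemma~\ref{previsible}, this is $\lesssim\sum_n\EE[w_n^2h_n]$.
\end{proof}

\begin{lem}\label{series}
Let $H=\sum h_n$. The events $\{H<\infty\}$ and $\{D<\infty\}$ agree almost
surely, and $\sum u_n$ converges in probability on them.
\end{lem}
\begin{proof}
Fix $K>0$ and let $w_n=\mathbf 1\{h_1+\dots+h_n\le K\}$, so that
$\sum w_nh_n\le K$. By Lemma~\ref{previsible} we have
$\EE\sum w_nu_n^2<\infty$. By Lemma~\ref{bessel}, the series
$\sum w_n(u_n-h_n/2)$ converges in $L_2$. On $\{H\le K\}$ all the $w_n$ equal
$1$. Letting $K\to\infty$, we see that on $\{H<\infty\}$ the sum $D$ is almost
surely finite and $\sum u_n$ converges in probability.

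For the converse, let $v_n=\EE[u_n^2\mid\CG_n]\asymp h_n$ and
$w_n=(1+v_1+\dots+v_n)^{-1}$. Then $\sum w_n^2v_n\le1$. By
Lemma~\ref{bessel}, the partial sums of $\sum w_n(u_n^2-v_n)$ converge in
$L_2$, and hence almost surely along a subsequence. On $\{H=\infty\}$ we have
$\sum w_nv_n=\infty$ by the Abel--Dini theorem. Hence
$D\ge\sum w_nu_n^2=\infty$ almost surely on this event.
\end{proof}

We can now finish the proof of Theorem~\ref{main}. We have
$\log(p_n/q_n)=-2u_n+O(u_n^2)$ when $|u_n|\le1/2$. By Lemma~\ref{series}, the
ratio $P_N/Q_N$ therefore converges in $\nu$-measure on $A$ to a function $R$
with $0<R<\infty$. If $g\ge0$ is a polynomial, then \eqref{cut} gives
$$
\int g\,d\mu=\int gP_N\,d\tau_N=\int g\,\frac{P_N}{Q_N}\,d\nu
$$
for all large $N$. By Fatou's lemma, $\mu\ge\mathbf 1_AR\,\nu$, so
$\nu|_A\ll\mu$.

The set $A$ is unchanged when $\mu$ and $\nu$ are interchanged. Hence the two
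measures are equivalent on $A$, and also $\nu\ge\mathbf 1_AR^{-1}\mu$. Thus
$d\mu/d\nu=R$ on $A$. Together with Lemma~\ref{sing}, this proves the theorem.
\qed

\subsection{Proof of Theorem~\ref{counter}}
The idea is to make the mass near the zeros of a factor depend on the position
of those zeros on the circle. We build the products from consecutive blocks.

\begin{defn}
A {\em block} is given by an integer $J\ge1$, complex numbers
$\beta_1,\dots,\beta_J$ with $|\beta_j|\le1/2$, integers
$m_1,\dots,m_J\ge0$ with sum $m$, and an integer $\lambda\ge\max(4,4m)$. Its
frequencies are
$$
\lambda,\quad4\lambda+m_1,\quad\dots,\quad4^J\lambda+m_J .
$$
At the first of these the coefficients are $b=-1$ and $a=-1+16^{-J}$. At
$4^j\lambda+m_j$ they are $a=b=\beta_j$. The {\em weight} of the block is the
polynomial
$$
W(t)=64^{-J}\prod_{j=1}^J\big(1+\re(\beta_je^{im_jt})\big).
$$
\end{defn}

We require the next block to start at a frequency of at least
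$4^{J+1}\lambda$. All ratios of consecutive frequencies then exceed $3$. We
also require the sum of $(1+m)/\lambda$ over all blocks to be finite. Both
requirements are met if each $\lambda$ is chosen large enough.

\begin{lem}\label{block}
For $(\mu+\nu)$-a.e.\ $t$, we have $D(t)<\infty$ if and only if the sum of
$W(t)$ over all blocks is finite.
\end{lem}
\begin{proof}
Only the first index $n$ of each block contributes to $H$. Put
$\epsilon=16^{-J}$, so that $\sigma_n=\epsilon/2$. The function $\Pi\chi_n$ is
comparable to the polynomial $\Pi\,(p_n-q_n)^2T_n$, whose degree is at most
$$
\big(\tfrac94+\sqrt2\cdot4^J\big)\lambda\le2\cdot4^J\lambda\le\lambda_{n+J+1}/2 .
$$
By \eqref{cut}, the numerator in \eqref{h} is thus comparable to
$\int\Pi Q_{n-1}\Phi(\lambda t,t)\,dt$, where
$$
\Phi(\theta,t)=\frac{\epsilon^2\cos^2\theta}{\epsilon+(2-\epsilon)(1-\cos\theta)}
\prod_{j=1}^J\big(1+\re(\beta_je^{i(4^j\theta+m_jt)})\big).
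$$
For fixed $\theta$, the function $\Pi Q_{n-1}\Phi(\theta,\cdot)$ is a
polynomial of degree less than $\lambda$. Applying \eqref{per} to each of its
terms, we may replace $\Phi(\lambda t,t)$ by the mean
$\int\Phi(\theta,t)\,d\theta$.

We show that this mean is comparable to $W(t)$. For $0\le j\le J$ let
$$
U_j=\{|\theta|\le\pi4^{-j}\},\qquad
\omega_j=\prod_{l\le j}\big(1+\re(\beta_le^{im_lt})\big).
$$
The logarithm of each factor is a $1$-Lipschitz function of its phase. So on
$U_j$ the product of the first $j$ factors in $\Phi$ is comparable to
$\omega_j$. The product of the other $J-j$ factors has mean $1$ and period
$2\pi4^{-j}$. Hence the whole product has integral $\asymp4^{-j}\omega_j$ over
$U_j$.

The fraction in $\Phi$ is $\lesssim\epsilon^216^j$ on $U_j\setminus U_{j+1}$
for $j<J$, and it is $\asymp\epsilon^216^J$ on $U_J$. Since
$\omega_{j+1}\ge\omega_j/2$, we get
$$
\epsilon^24^J\omega_J\lesssim\int\Phi(\theta,t)\,d\theta
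\lesssim\epsilon^2\sum_{j\le J}4^j\omega_j\lesssim\epsilon^24^J\omega_J=W(t).
$$
As $\deg(\Pi W)\le\lambda/2$, another use of \eqref{cut} gives
$h_n\asymp\EE[W\mid\CG_n]$.

We have $0<W\le1$, so $|W'|\le m$ by Bernstein's inequality. By \eqref{mom},
$$
\EE\big|\EE[W\mid\CG_n]-W(t)\big|\le2\,\EE\big|W(Y_{k(n)-1})-W(t)\big|
\lesssim m/\lambda ,
$$
which is summable over the blocks. Lemma~\ref{series} now gives the assertion
for $\nu$. The argument applies equally to the observation chain of $\mu$,
because $\chi_n$ is symmetric in $p_n$ and $q_n$, and the other factors of the
block are common to the two products.
\end{proof}

To prove (i), take for each $J=1,2,\dots$ in turn $64^J$ blocks with all
$\beta_j=1/2$ and all $m_j=1$. Let the block that starts at index $n$ have
$\lambda=4^n$. Its parameters satisfy $m=J\le n$, so all our requirements
hold, and every $\lambda_n$ is $4^n$ or $4^n+1$. The sum of the weights is
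$$
\sum_{J\ge1}\big(1+\tfrac12\cos t\big)^J,
$$
which is finite exactly when $\cos t<0$. Now apply Lemma~\ref{block} and
Theorem~\ref{main}. By \eqref{cut}, $\cos t$ has integral zero for both
measures. Since they have no atoms, they charge both half circles.

For (ii) and (iii) we proceed in stages. At stage $i$, let a continuous
function $\Psi_i\ge0$ be given; it may depend on the earlier stages. Choose a
real polynomial $\sum_{l=0}^L\re(\zeta_le^{\mathrm ilt})$ within $1/2$ of
$\log(\Psi_i+2^{-i})$. For a large integer $K$, form a block with $J=K(L+1)$
in which each pair $(\beta_j,m_j)=(\zeta_l/K,\,l)$ occurs $K$ times. If $K$ is
large enough, then $64^JW$ is within a factor $e$ of $\Psi_i+2^{-i}$. Stage
$i$ consists of $64^J$ such blocks, placed at sufficiently high frequencies.
By Lemma~\ref{block},
\begin{equation}\label{stages}
A=\Big\{\sum_i\Psi_i<\infty\Big\}\quad\text{up to a $(\mu+\nu)$-null set.}
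\end{equation}

For (ii), write $S=\bigcap O_k$ with decreasing open sets $O_k$. Each
$\mathbf 1_{O_k}$ is a countable sum of nonnegative continuous functions.
Enumerate all these functions as $\Psi_1,\Psi_2,\dots$. Their sum is infinite
exactly on $S$, so (ii) follows from \eqref{stages} and Theorem~\ref{main}.

For (iii), let $N=N(i)$ be the number of factors chosen before stage $i$, and
take
$$
\Psi_i=\min\big(1,\,(P_N/Q_N-\tfrac12)^+\big).
$$
This is continuous, with value $1$ at the zeros of $Q_N$, because $P_N>0$
everywhere. Choose a dyadic partition of $\TT$, of order at least $i$, such
that $Q_N/P_N$ oscillates by at most $1$ on each of its arcs $I$. Approximate
each $\mathbf 1_I$ from above and below by polynomials. By \eqref{cut}, if
stage $i$ starts at a high enough frequency, then
$$
\nu(I)\le2\int_IQ_N\,dt,\qquad\mu(I)\ge\frac12\int_IP_N\,dt,
$$
whatever the later choices are. Hence
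$\nu(I)/\mu(I)\le4\,(1+Q_N(t)/P_N(t))$ for $t\in I$.

The measures are singular on $\TT\setminus A$. By the differentiation theorem
for measures, the ratios $\nu(I)/\mu(I)$ of the dyadic arcs containing $t$
tend to infinity for $\nu$-a.e.\ $t\notin A$. For such $t$ we get
$\Psi_i(t)=0$ for all large $i$. By \eqref{stages}, this forces
$\nu(\TT\setminus A)=0$, so $\nu\ll\mu$.

On $A$ we have $\Psi_i\to0$ almost everywhere. By Theorem~\ref{main}, it
follows that $d\mu/d\nu\le1/2$ on $A$. Thus $\mu$ gives mass at least $1/2$ to
the $\nu$-null set $\TT\setminus A$. \qed

\subsection{Proof of Theorem~\ref{crit}}
(i) The measure $\chi_n\tau_n$ is invariant under rotation by
$2\pi/\lambda_n$. By \eqref{per} and \eqref{h}, $h_n=\int\chi_n\,d\tau_n$ is a
constant, comparable to the $n$th term of \eqref{tail}. By
Lemma~\ref{series}, $\nu(A)$ is $1$ if \eqref{tail} converges and $0$
otherwise. By symmetry, $\mu(A)$ is also $0$ or $1$. The measures are
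equivalent on $A$, so $\mu(A)=\nu(A)$, and (i) follows from
Theorem~\ref{main}.

(ii) Fix $n$, and let $N\ge n$ be the largest index with
$\lambda_N\le2\lambda_n/\sqrt{\sigma_n}$. By \eqref{cut}, \eqref{per} and the
bound $q_k\le2$,
$$
\int T_nQ_{n-1}\,d\tau_n=\int T_nQ_{n-1}\,q_{n+1}\cdots q_N\,dt
\le2^{N-n}\int T_n\,dt .
$$
With Lemma~\ref{one}(a) and (b), this gives
\begin{equation}\label{mean}
\EE h_n=\int\chi_nQ_{n-1}\,d\tau_n
\lesssim|c_n|^2+(|a_n|-|b_n|)^2\,\sigma_n^{-1/2}\,2^{N-n}.
\end{equation}
Since $\ell^{N-n}\le2/\sqrt{\sigma_n}$, we have
$\sigma_n^{-1/2}2^{N-n}\lesssim\sigma_n^{-\gamma(\ell)}$. So \eqref{suff}
implies $\EE H<\infty$, and hence $\nu(A)=1$. By symmetry $\mu(A)=1$, and
$\mu\sim\nu$.

(iii) Put $\eta_n=\lambda_n/\lambda_{n+1}$ and assume $\sum\eta_n^3<\infty$.
We show that $H$ is almost surely finite if $\sum\kappa_n<\infty$, and almost
surely infinite otherwise. The same then holds for the chain of $\mu$, and the
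first assertion follows. Both $h_n$ and $\kappa_n$ are $\gtrsim|c_n|^2$, so we
may assume that $\sum|c_n|^2<\infty$.

If $\sqrt{\sigma_n}\ge8\eta_n$, then the polynomial $\Pi\,(p_n-q_n)^2T_n$ has
degree at most $4\lambda_n/\sqrt{\sigma_n}\le\lambda_{n+1}/2$. By \eqref{cut},
\eqref{per} and \eqref{h},
$$
h_n\asymp\int(p_n-q_n)^2T_n\,dt\asymp\kappa_n .
$$
If $\sqrt{\sigma_n}<8\eta_n$, then the index $N$ in \eqref{mean} satisfies
$N=n$ or $3^{N-n-1}\le2\eta_n/\sqrt{\sigma_n}$. In either case
$2^{N-n}\lesssim\eta_n/\sqrt{\sigma_n}$. Since
$\big||a_n|-|b_n|\big|\le2\sigma_n$, we obtain
$\EE h_n\lesssim|c_n|^2+\eta_n^3$. Lemma~\ref{one} also gives
$\kappa_n\lesssim|c_n|^2+\sigma_n^{3/2}\lesssim|c_n|^2+\eta_n^3$. These
indices therefore contribute a finite amount to $\sum\kappa_n$, and almost
surely to $H$. This proves the first assertion.

Finally, suppose that $\lambda_n$ divides $\lambda_{n+1}$ and
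$\sum\eta_n^3=\infty$. Put
$$
S_n=1+\sum_{k\le n}\eta_k^3,\qquad\epsilon_n=\eta_n^2S_n^{-2/3},\qquad
b_n=-1,\qquad a_n=-1+\epsilon_n .
$$
Then $q_{n+1}/q_n=\big|\sum_{0\le j<1/\eta_n}e^{ij\lambda_nt}\big|^2$. By
\eqref{cut},
$$
\int\chi_n\,d\tau_n\le\epsilon_n^2\int\frac{q_{n+1}}{q_n}\,d\tau_{n+1}
=\frac{\epsilon_n^2}{\eta_n}=\eta_n^3S_n^{-4/3}.
$$
This is summable, so $\mu\sim\nu$ by (i). On the other hand,
$\chi_n\gtrsim\epsilon_n$ whenever $\lambda_nt$ is within $\sqrt{\epsilon_n}$
of $2\pi\mathbb Z$. Hence $\kappa_n\gtrsim\epsilon_n^{3/2}=\eta_n^3/S_n$, and
\eqref{kak} diverges by the Abel--Dini theorem. \qed

\section{Open questions}\noindent
The proofs above leave the following two points undecided.

\subsection{Question 1}
Does Theorem~\ref{main} hold for Riesz products over an arbitrary dissociate
set of characters of a compact abelian group? The computation in
Lemma~\ref{sing} is not specific to the circle. The observation chain and
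Lemma~\ref{outer}, however, use the order of the integers and the growth of
the frequencies.

\subsection{Question 2}
Which growth conditions on the frequencies imply the dichotomy? By
Theorem~\ref{crit}(iii), it holds when
$\sum(\lambda_n/\lambda_{n+1})^3<\infty$, and the exponent $3$ is sharp for
Kakutani's criterion. Our counterexamples to the dichotomy itself use
arbitrarily long runs of bounded ratios. It may be that
$\sum(\lambda_n/\lambda_{n+1})^r<\infty$ for some $r<\infty$ is already enough
for the dichotomy.

\end{document}
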